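\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbF{\mathbb{F}}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\bfG{\mathbf{G}}
\def\bfH{\mathbf{H}}
\def\bfL{\mathbf{L}}
\def\bfS{\mathbf{S}}
\def\scrA{\mathscr{A}}
\def\scrH{\mathscr{H}}
\def\frakS{\mathfrak{S}}
\def\End{\operatorname{End}\nolimits}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Ind{\operatorname{Ind}\nolimits}
\def\Irr{\operatorname{Irr}\nolimits}
\def\pr{\operatorname{pr}\nolimits}
\def\op{{\operatorname{op}\nolimits}}
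\def\GL{\operatorname{GL}\nolimits}
\def\Sp{\operatorname{Sp}\nolimits}

\title[Ramified Hecke algebras]{Ramified Hecke algebras of finite reductive groups\\ in non-defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the endomorphism algebra of a Harish-Chandra induced cuspidal module, for all finite reductive groups and all non-defining characteristics. It is an Iwahori-Hecke algebra extended by a group of diagram automorphisms, with no cocycle. We show that the reflection group and the parameters depend only on the block of the cuspidal module, that they are given by a closed formula in ordinary character degrees, and that the parameters are powers of $q$. We also prove that every simple module of a Levi subgroup extends to its stabilizer in the normalizer.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

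Let $G=\bfG(\bbF_q)$ be a finite reductive group of characteristic $p$, and let $k$ be an algebraically closed field of characteristic $\ell\neq p$. Harish-Chandra theory sorts the simple $kG$-modules into series, one for each conjugacy class of pairs $(L,E)$ where $L$ is a Levi subgroup and $E$ is a cuspidal simple $kL$-module. The members of the series of $(L,E)$ are indexed by the simple modules of the \emph{ramified Hecke algebra}
$$\scrH(kG,E)=\End_{kG}(R_L^G(E))^\op.$$
A classification of the simple $kG$-modules therefore has two halves: finding the cuspidal pairs, and computing their ramified Hecke algebras. This paper deals with the second half.

\smallskip

Let $W(L,E)$ be the stabilizer of $E$ in $N_G(L)/L$. By the work of Howlett-Lehrer \cite{HL} for $\ell=0$ and of Geck-Hiss-Malle \cite{GHM96} for $\ell>0$, the algebra $\scrH(kG,E)$ is a deformation of a twisted group algebra of $W(L,E)$. Their description involves three pieces of data which it does not compute:
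\begin{itemize}
\item[(a)] a normal reflection subgroup of $W(L,E)$,
\item[(b)] a parameter for each of its reflections,
\item[(c)] a $2$-cocycle.
\end{itemize}

\smallskip

In characteristic zero these data are known. Each parameter is the ratio of the degrees of two irreducible characters, and Lusztig determined the parameters as part of his classification \cite{Lu84}. The cocycle is trivial by results of Lusztig \cite{Lu84} and Geck \cite{Ge}. These methods do not apply when $\ell>0$, because a cuspidal module need not lift to characteristic zero and its dimension is usually unknown. The algebras have been computed for $\GL_n(q)$ by Dipper \cite{Di} and for classical groups at linear primes by Gruber-Hiss \cite{GrH}. They are known for liftable modules under a stability hypothesis \cite{GHM94}, which Dudas-Malle \cite{DM} verified in many cases. Dudas-Varagnolo-Vasserot \cite{DVV} used categorical actions to compute them for unipotent modules of unitary groups and of groups of types B and C, and recorded the determination of the parameters in general as an open problem.

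\smallskip

We determine (a), (b) and (c) with no assumption on $\bfG$, on $q$, on $\ell\neq p$ or on the block. Let $M$ be a Levi subgroup in which $L$ is maximal. For an ordinary irreducible character $\chi$, let $q^{f(\chi)}$ be the degree of the Alvis-Curtis dual of $\chi$ divided by the degree of $\chi$. For $\psi\in\Irr(L)$ we set
$$
v_L^M(\psi)=-1+\sum_{\chi\in\Irr(M)}\frac{\langle\chi,R_L^M\psi\rangle\,\chi(1)}{(R_L^M\psi)(1)}\;q^{2f(\chi)-2f(\psi)}.
$$
This number lies in $\bbZ[1/p]$, and its class modulo $\ell$ depends only on the $\ell$-block of $\psi$. Now let $\psi$ be \emph{any} ordinary irreducible character in the block of $E$; it need not be cuspidal. Our main result, Theorem \ref{thm:main}, says that
\begin{itemize}
\item the reflections of the subgroup (a) correspond to the Levi subgroups $M$ such that $v_L^M(\psi)\not\equiv0$ modulo $\ell$,
\item the parameter $u$ attached to $M$ satisfies $u+u^{-1}-2\equiv v_L^M(\psi)$, and it is a power of $q$,
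\item the cocycle is trivial.
\end{itemize}
In particular, one can compute the reflection group and the parameters without knowing anything about $E$ except its block. The last assertion follows from Theorem \ref{thm:ext}: every simple module of a Levi subgroup, cuspidal or not, extends to its stabilizer in the normalizer.

\smallskip

As in \cite{DVV}, we work with endomorphisms of the induction functor rather than of one induced module. Let $e_U$ and $e_{U^-}$ be the idempotents of two opposite unipotent radicals. The element $y=|U|\,e_Ue_{U^-}e_U$ plays the role of a relative full twist. We show in Theorem \ref{thm:twist} that it is the quotient of a central element of $\bbZ[1/p]M$ by a central element of $\bbZ[1/p]L$. This gives its eigenvalues in every characteristic. The constant term of $y^2$ is central in $\bbZ[1/p]L$, and its central characters give the formula above.

\smallskip

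Two of these ideas have precedents. For a Borel subgroup, Theorem \ref{thm:twist} is equivalent to an identity of Kawanaka \cite{Ka}; see Trinh \cite{Tr} for its relation with the full twist. Losev and Shelley-Abrahamson \cite{LS} used full twists to compute the parameters of the analogous algebras for rational Cherednik algebras. The presentation in \S\ref{sec:pres} is that of \cite{HL,GHM96}. We reprove it because we need it for a slightly larger class of groups, and with a precise normalization.

\smallskip

We do not classify the cuspidal modules, and we do not compute decomposition numbers. The group $W(L,E)$ itself depends on $E$ and not only on its block.

\smallskip

Section \ref{sec:HC} fixes the notation and introduces the intertwining operators. Section \ref{sec:twist} is about the full twist and the invariant $v_L^M$. We compute the parameters in Section \ref{sec:param} and prove the extension theorem in Section \ref{sec:cocycle}. Section \ref{sec:main} contains the main theorem and some examples.

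\section{Harish-Chandra theory}\label{sec:HC}

Throughout the paper, $\bfG$ is a connected reductive group over $\bbF_q$ and $G=\bfG(\bbF_q)$. Parabolic subgroups of $G$ are the groups of rational points of rational parabolic subgroups of $\bfG$, and Levi subgroups are their rational Levi complements. For a Levi subgroup $L=\bfL(\bbF_q)$ we write $N_G(L)$ for $N_\bfG(\bfL)(\bbF_q)$. We allow $\ell=0$, and we fix a square root of $p$ in $k$. For a $p$-subgroup $U$ we set $e_U=|U|^{-1}\sum_{g\in U}g$.

\subsection{Levi subgroups and chambers}\label{sec:chambers}

Let $\bfS$ be a maximal split torus of $\bfG$, let $N=N_\bfG(\bfS)(\bbF_q)$, and let $\Phi$ be the set of roots of $\bfS$. Let $V$ be the real span of the cocharacters of $\bfS$, with an $N$-invariant scalar product. A vector $x\in V$ defines a parabolic subgroup $P_x$, whose roots are the $\alpha\in\Phi$ such that $\alpha(x)\geqslant0$.

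We only consider Levi subgroups $L$ such that $\bfS\subset\bfL$. Let $X_L\subset V$ be the subspace on which the roots of $L$ vanish. The group $N_G(L)/L$ acts faithfully on $X_L$ by isometries. The \emph{hyperplanes} of $X_L$ are the kernels of the nonzero restrictions of roots to $X_L$. They divide $X_L$ into \emph{chambers}. The chambers $C$ index the parabolic subgroups $P_C=L\ltimes U_C$ with Levi complement $L$, and we abbreviate $e_C=e_{U_C}$.

Each hyperplane $H$ equals $X_{M_H}$ for a Levi subgroup $M_H$ in which $L$ is maximal. The group $N_{M_H}(L)/L$ fixes $H$ pointwise. So it is either trivial or generated by the orthogonal reflection $s_H$. Let $U_H$ and $U_H^-$ be the unipotent radicals of the two parabolic subgroups of $M_H$ with Levi complement $L$. If $C$ and $C'$ are adjacent along $H$ then, up to exchanging them,
\begin{equation}\label{eq:adjacent}
U_C=U_H\ltimes U',\qquad U_{C'}=U_H^-\ltimes U',
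\end{equation}
where $U'$ is the unipotent radical of a parabolic subgroup with Levi complement $M_H$.

\begin{lemma}\label{lem:gallery}
If no hyperplane separates $C'$ from both $C$ and $C''$, then $e_Ce_{C'}e_{C''}=e_Ce_{C''}$.
\end{lemma}

\begin{proof}
We have $U_{C'}=(U_{C'}\cap U_C)(U_{C'}\cap U_{-C})$. By assumption, the second factor lies in $U_{C''}$. Hence $e_{C'}$ is a product of two idempotents, the first absorbed by $e_C$ and the second by $e_{C''}$.
\end{proof}

\subsection{Intertwining operators}\label{sec:inter}

Fix Levi subgroups $L\subset K$ and a group $\widetilde K$ such that $K\subset\widetilde K\subset N_G(K)$. The main case is $K=\widetilde K=G$; a group $\widetilde K\neq K$ appears only in \S\ref{sec:ext0}. In this subsection, hyperplanes and chambers are taken relative to $K$. Thus we keep only the hyperplanes of $X_L$ which contain $X_K$, and $U_C\subset K$.

Let $E$ be a cuspidal simple $kL$-module. Let $\widetilde N$ be its stabilizer in $\widetilde K\cap N_G(L)$ and set $\widetilde W=\widetilde N/L$. \emph{We assume that $E$ extends to $\widetilde N$, and we fix an extension.} For each chamber $C$ we set
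$$R_C=k\widetilde K e_C\otimes_{kL}E.$$
Let $d(C,C')$ be the product of the integers $|U_H|$ over the hyperplanes $H$ which separate $C$ from $C'$. For $w\in\widetilde W$ with representative $n\in\widetilde N$, we define homomorphisms of $k\widetilde K$-modules
\begin{align*}
j_{C',C}&:R_C\to R_{C'}, & ge_C\otimes x&\mapsto d(C,C')^{1/2}\,ge_Ce_{C'}\otimes x,\\
\rho_w&:R_C\to R_{wC}, & ge_C\otimes x&\mapsto ge_Cn^{-1}\otimes nx.
\end{align*}
The map $\rho_w$ does not depend on $n$, and we have
\begin{equation}\label{eq:rho}
\rho_w\rho_{w'}=\rho_{ww'},\qquad \rho_w\,j_{C',C}=j_{wC',wC}\,\rho_w.
\end{equation}
Under the hypothesis of Lemma \ref{lem:gallery} we have
\begin{equation}\label{eq:j}
j_{C'',C'}\,j_{C',C}=j_{C'',C}.
\end{equation}
Fix a chamber $C$ and set $B_w=\rho_w\,j_{w^{-1}C,C}\in\End(R_C)$. As a vector space, $R_C$ is the direct sum of the subspaces $ge_C\otimes E$ for $g\in\widetilde K/P_C$. We call \emph{constant term} of an endomorphism of $R_C$ its component from $e_C\otimes E$ to itself. The next lemma is the usual consequence of the Mackey formula, see \cite{HL,GHM96}.

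\begin{lemma}\label{lem:basis}
The $B_w$ for $w\in\widetilde W$ form a basis of $\End_{k\widetilde K}(R_C)$. The constant term of $B_w$ is zero if $w\neq1$.
\end{lemma}

\begin{proof}
We have $\End_{k\widetilde K}(R_C)=\Hom_{kL}(E,e_CR_C)$. The module $e_CR_C$ is the direct sum of the contributions of the double cosets $P_CnP_C$, with $n\in N\cap\widetilde K$. Suppose that $n$ does not normalize $\bfL$. Then $U'=L\cap n^{-1}U_Cn$ is the unipotent radical of a proper parabolic subgroup of $L$, and $e_Cne_C=e_Cne_Ce_{U'}$. Since $E$ is cuspidal, the contribution of $n$ is zero. If $n$ normalizes $\bfL$, its contribution is $e_Cne_C\otimes E\simeq{}^nE$. Finally, $B_w$ maps $e_C\otimes E$ isomorphically onto the contribution of a representative of $w^{-1}$.
\end{proof}

\section{The full twist}\label{sec:twist}

In this section $\Lambda=\bbZ[1/p]$. If $\chi$ is an ordinary irreducible character, $\omega_\chi$ denotes its central character.

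\subsection{A central unit}

Let $r(Q)$ be the semisimple $\bbF_q$-rank of a Levi complement of the parabolic subgroup $Q$, and let $U_Q$ be the unipotent radical of $Q$. We set
$$z_G=\sum_Q(-1)^{r(Q)}\,e_{U_Q}\ \in Z(\Lambda G),$$
where $Q$ runs over all parabolic subgroups of $G$, including $G$.

Let $D_G$ be the Alvis-Curtis duality \cite{Al,Cu}. It is the alternating sum of the operators $R_L^G\,{}^*\!R_L^G$ over the standard Levi subgroups, and it is an isometric involution. Thus $D_G\chi=\pm\chi^*$ for an irreducible character $\chi^*$.

\begin{lemma}\label{lem:z}
The element $z_G$ is a unit of $\Lambda G$. For each $\chi\in\Irr(G)$ there is an integer $f(\chi)$ such that
$$\omega_\chi(z_G)=(D_G\chi)(1)/\chi(1)=\pm q^{f(\chi)}.$$
\end{lemma}

\begin{proof}
If $Q$ has Levi complement $L$, then $\chi(e_{U_Q})=({}^*\!R_L^G\chi)(1)$, and $Q$ has $|G:Q|$ conjugates. Hence $\chi(z_G)=(D_G\chi)(1)$. The number $\omega_\chi(z_G)$ is rational and integral over $\Lambda$, so it lies in $\Lambda$. Its inverse is $\omega_{\chi^*}(z_G)$, which also lies in $\Lambda$. So all eigenvalues of $z_G$ are units of $\Lambda$, and $z_G$ is invertible.

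Let $d_\chi(t)$ be the degree polynomial of $\chi$, and let $\nu$ be the number of positive roots of $\bfG$. This polynomial is a constant multiple of a product of cyclotomic polynomials and a power of $t$, and $d_{\chi^*}(t)=\pm t^\nu d_\chi(t^{-1})$, see \cite[\S3.4]{GM}. We obtain the last equality with
\begin{equation}\label{eq:f}
f(\chi)=\nu-a(\chi)-A(\chi),
\end{equation}
where $a(\chi)$ and $A(\chi)$ are the valuation and the degree of $d_\chi(t)$.
\end{proof}

\subsection{Factorization of the full twist}

Let $P=L\ltimes U$ be a parabolic subgroup of $G$ and let $P^-=L\ltimes U^-$ be the opposite one. We set
$$y=|U|\,e_Ue_{U^-}e_U\ \in\Lambda G.$$
This element commutes with $L$. So right multiplication by $y$ is an endomorphism of the functor $R_L^G$, which we denote again by $y$.

\begin{theorem}\label{thm:twist}
We have $z_G\,e_U=z_L\,y$.
\end{theorem}

\begin{proof}
We use a cancellation of the kind familiar from the theory of duality \cite{Cu,DL}. Since $z_G$ is central,
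\begin{equation}\label{eq:sum}
z_Ge_U=\sum_Q(-1)^{r(Q)}\,e_Ue_{U_Q}e_U.
\end{equation}
For each $Q$, the group $Q^+=(P\cap Q)U_Q$ is a parabolic subgroup contained in $Q$, with unipotent radical $(U\cap Q)U_Q$. Hence $e_{U_{Q^+}}e_U=e_{U_Q}e_U$. We group the terms of \eqref{eq:sum} according to $Q^+$.

Fix a parabolic subgroup $Q_0$. To compute the sum of the signs $(-1)^{r(Q)}$ over all $Q$ with $Q^+=Q_0$, choose a maximal split torus common to $P$ and $Q_0$. Write $P=P_x$. Choose a basis $\Delta$ of the roots for which $Q_0$ is the standard parabolic subgroup $P_J$ attached to some $J\subset\Delta$. The parabolic subgroups containing $Q_0$ are the $P_{J'}$ with $J\subset J'\subset\Delta$. The roots of $P_{J'}^+$ are those of $U_{P_{J'}}$, together with the roots $\alpha$ in the span of $J'$ such that $\alpha(x)\geqslant0$. Therefore
$$P_{J'}^+=P_J\iff \alpha(x)=0\ \text{for }\alpha\in J\quad\text{and}\quad\alpha(x)>0\ \text{for }\alpha\in J'\smallsetminus J.$$
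The sum of $(-1)^{|J'|}$ over these subsets $J'$ vanishes, unless $\alpha(x)=0$ for $\alpha\in J$ and $\alpha(x)\leqslant0$ for $\alpha\in\Delta\smallsetminus J$. In that case it equals $(-1)^{r(Q_0)}$. This case occurs exactly when $Q_0\subset P_{-x}$, that is, when $Q_0$ is contained in a parabolic subgroup opposite to $P$.

So we may restrict the sum \eqref{eq:sum} to the subgroups $Q$ which lie in a parabolic subgroup opposite to $P$. These opposite subgroups are the $|U|$ distinct conjugates $gP^-g^{-1}$ with $g\in U$. Since they are conjugate, no parabolic subgroup lies in two of them, and they all contribute equally. The parabolic subgroups of $G$ contained in $P^-$ are the groups $Q=Q'U^-$, with $Q'$ parabolic in $L$. They satisfy $r(Q)=r(Q')$ and $e_{U_Q}=e_{U_{Q'}}e_{U^-}$. Thus $z_Ge_U=|U|\,e_Uz_Le_{U^-}e_U=z_Ly$.
\end{proof}

\begin{corollary}\label{cor:eigen}\hfill
\begin{itemize}
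\item[$\mathrm{(a)}$] If $E$ is a simple $kL$-module, then $y$ acts on $R_L^G(E)$ as $z_G$ divided by the scalar by which $z_L$ acts on $E$.
\item[$\mathrm{(b)}$] If $\psi\in\Irr(L)$ and $\chi$ is a constituent of $R_L^G\psi$, then $y$ acts on the $\chi$-isotypic part of $R_L^G\psi$ by the scalar
$$\omega_\chi(z_G)/\omega_\psi(z_L)=q^{f(\chi)-f(\psi)}.$$
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:twist} and Lemma \ref{lem:z} we have $y=z_Ge_Uz_L^{-1}$. This proves (a), and it proves (b) up to a sign. The sign is $+$ because $e_Ue_{U^-}e_U$ is positive semi-definite in any unitary representation of $G$.
\end{proof}

\subsection{An invariant of blocks}

For $x\in e_U\Lambda Ge_U$, the part of $x$ supported on $P$ equals $\pr(x)e_U$ for a unique element $\pr(x)\in\Lambda L$. The map $\pr$ is a morphism of $(L,L)$-bimodules. If $x$ commutes with $L$, then $\pr(x)$ is central, and it is the constant term of the endomorphism of $R_L^G(E)$ defined by $x$, for any $L$-module $E$. Since $U^-\cap P=1$, we have
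\begin{equation}\label{eq:pr}
\pr(y)=1.
\end{equation}

\begin{definition}
We set $v_L^G=\pr(y^2)-1\in Z(\Lambda L)$. We denote by $v_L^G(E)\in k$ the scalar by which this element acts on a simple $kL$-module $E$, and we write $v_L^G(\psi)=\omega_\psi(v_L^G)$ for $\psi\in\Irr(L)$.
\end{definition}

\begin{proposition}\label{prop:v}
For each $\psi\in\Irr(L)$ we have
\begin{equation}\label{eq:v}
v_L^G(\psi)=-1+\sum_{\chi\in\Irr(G)}\frac{\langle\chi,R_L^G\psi\rangle\,\chi(1)}{(R_L^G\psi)(1)}\;q^{2f(\chi)-2f(\psi)}.
\end{equation}
This number lies in $\Lambda$. If $E$ is a simple $kL$-module in the block of $\psi$, then $v_L^G(E)$ is the image of $v_L^G(\psi)$ in $k$.
\end{proposition}

\begin{proof}
The group $G$ commutes with $y^2$ and permutes transitively the $|G:P|$ summands of the induced module affording $R_L^G\psi$. So the trace of $y^2$ on this module is $|G:P|\,\psi(\pr(y^2))$. Computing the same trace with Corollary \ref{cor:eigen}(b) gives \eqref{eq:v}. The number $v_L^G(\psi)$ is rational and integral over $\Lambda$, hence it lies in $\Lambda$. The last assertion holds because $v_L^G$ is central in $\Lambda L$.
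\end{proof}

Formula \eqref{eq:v} shows that $v_L^G$ does not depend on $P$. By \eqref{eq:pr}, the eigenvalues of $y$ on $R_L^G\psi$ have mean $1$, and $v_L^G(\psi)$ is their variance. In particular, if $y$ has only two eigenvalues $y_1,y_2$ on $R_L^G\psi$, then
\begin{equation}\label{eq:two}
v_L^G(\psi)=(y_1-1)(1-y_2).
\end{equation}

For a hyperplane $H$ of $X_L$ we abbreviate $v_H=v_L^{M_H}$. For a block $b$ of $kL$ we write $v_H(b)$ for the common value of $v_H(E)$ on the simple modules of $b$.

\section{The parameters}\label{sec:param}

In this section $E$ is a cuspidal simple $kL$-module.

\subsection{Relative rank one}\label{sec:rankone}

Let $H$ be a hyperplane of $X_L$ and set $M=M_H$. We apply \S\ref{sec:inter} with $K=\widetilde K=M$. There are two chambers $C$ and $-C$, and $j_{C,-C}\,j_{-C,C}=y$. The group $\widetilde W$ has order at most $2$, so $E$ extends to $\widetilde N$.

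\begin{theorem}\label{thm:rankone}\hfill
\begin{itemize}
\item[$\mathrm{(a)}$] If $v_H(E)=0$, then $y$ is the identity of $R_L^M(E)$.
\item[$\mathrm{(b)}$] If $v_H(E)\neq0$, then $s_H\in\widetilde W$. The operator $B=B_{s_H}$ satisfies $B^2=1+\beta B$ for some $\beta\in k$ with $\beta^2=v_H(E)$.
\item[$\mathrm{(c)}$] The solutions $u\in k^\times$ of $u+u^{-1}-2=v_H(E)$ are powers of $q$. More precisely, let $\psi\in\Irr(L)$ be such that $E$ occurs in its reduction. Then each solution equals $q^{f(\chi)-f(\psi)}$ for some constituent $\chi$ of $R_L^M\psi$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose first that $\widetilde W=1$. By Lemma \ref{lem:basis} the operator $y$ is a scalar, and this scalar is $1$ by \eqref{eq:pr}. Taking the constant term of $y^2$ gives $v_H(E)=0$.

Suppose now that $\widetilde W=\{1,s_H\}$. By \eqref{eq:rho} we have $B^2=y$. By Lemma \ref{lem:basis} and \eqref{eq:pr}, there is $\beta\in k$ such that $y=1+\beta B$. Then
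$$y^2=1+2\beta B+\beta^2(1+\beta B),$$
whose constant term is $1+\beta^2$. Hence $v_H(E)=\beta^2$. This proves (a) and (b).

For (c), we claim that each solution $u$ is an eigenvalue of $y$ on $R_L^M(E)$. If $v_H(E)=0$, then $u=1$ and this follows from (a). Otherwise write $\beta=t-t^{-1}$, so that the solutions are $t^2$ and $t^{-2}$. The operator $B$ is not a scalar, so its minimal polynomial has the roots $t$ and $-t^{-1}$. Since $y=B^2$, the claim follows.

By Corollary \ref{cor:eigen}(a), the module $R_L^M(E)$ thus has a composition factor $S$ on which $z_M$ acts by the image of $u\,\omega_\psi(z_L)$. As $R_L^M$ is exact, $S$ occurs in the reduction of a constituent $\chi$ of $R_L^M\psi$. So $u$ is the image of $\omega_\chi(z_M)/\omega_\psi(z_L)$, and we conclude by Corollary \ref{cor:eigen}(b).
\end{proof}

\subsection{The presentation}\label{sec:pres}

We return to the general setting of \S\ref{sec:inter}, including the assumption that $E$ extends to $\widetilde N$. Let $\scrA$ be the set of hyperplanes $H\supset X_K$ such that $v_H(E)\neq0$. This set is stable under $\widetilde W$. By Theorem \ref{thm:rankone}(b), the reflections $s_H$ with $H\in\scrA$ belong to $\widetilde W$. They generate a normal subgroup $W_0$. Since they form a set stable under conjugation, they are all the reflections of $W_0$.

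Let $\mathcal C$ be the chamber of $W_0$ which contains $C$. It makes $W_0$ a Coxeter group, and
$$\widetilde W=W_0\rtimes\Omega,$$
where $\Omega$ is the stabilizer of $\mathcal C$. Choose $u_H\in k^\times$ for $H\in\scrA$, constant on the $\widetilde W$-orbits, such that $u_H+u_H^{-1}-2=v_H(E)$. Let $\bfH(W_0,u)$ be the Iwahori-Hecke algebra of $W_0$ over $k$, with quadratic relations
$$(T_s-u_H)(T_s+1)=0\qquad\text{for each simple reflection } s=s_H.$$
The group $\Omega$ acts on it by permuting the generators.

\begin{proposition}\label{prop:pres}
There is an isomorphism $\bfH(W_0,u)\rtimes\Omega\to\End_{k\widetilde K}(R_C)$ which sends $T_w\cdot\omega$ to a nonzero multiple of $B_{w\omega}$, for all $w\in W_0$ and $\omega\in\Omega$.
\end{proposition}

\begin{proof}
Let $D$ and $D'$ be chambers which are adjacent along a hyperplane $H$. By \eqref{eq:adjacent}, the maps $j_{D',D}$ and $j_{D,D'}$ are obtained by induction from the corresponding maps for $M_H$. The same holds for $\rho_{s_H}$ if $s_H\in\widetilde W$. So Theorem \ref{thm:rankone} gives the following.
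\begin{itemize}
\item[(i)] If $H\notin\scrA$, then $j_{D,D'}\,j_{D',D}=1$.
\item[(ii)] If $H\in\scrA$, then $B=\rho_{s_H}j_{D',D}$ satisfies $B^2=1+\beta_HB$, with $\beta_H^2=v_H(E)$.
\end{itemize}
The scalar $\beta_H$ is computed in $M_H$, so it depends at most on the side of $H$ on which $D$ lies. Conjugation by $\rho_{s_H}$ shows that it does not depend on this side. Conjugation by $\rho_w$ then shows that $\beta_{wH}=\beta_H$ for all $w\in\widetilde W$.

\smallskip

We claim that
\begin{equation}\label{eq:j2}
j_{D'',D'}\,j_{D',D}=j_{D'',D}
\end{equation}
as soon as no hyperplane \emph{of $\scrA$} separates $D'$ from both $D$ and $D''$. Choose a minimal gallery $D'=D_0,D_1,\dots,D_m=D''$. By \eqref{eq:j}, it suffices to show that $j_{D_{i+1},D_i}\,j_{D_i,D}=j_{D_{i+1},D}$ for each $i$. Let $H$ be the hyperplane between $D_i$ and $D_{i+1}$. If $H$ does not separate $D_i$ from $D$, we apply \eqref{eq:j}. Otherwise $H$ separates $D'$ from both $D$ and $D''$, so $H\notin\scrA$. In that case $j_{D_i,D}=j_{D_i,D_{i+1}}\,j_{D_{i+1},D}$ by \eqref{eq:j}, and we apply (i). The claim is proved.

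\smallskip

Let $l(w)$ be the number of hyperplanes of $\scrA$ which separate $C$ from $wC$. This function is the Coxeter length on $W_0$, and it vanishes on $\Omega$. By \eqref{eq:rho} we have
$$B_wB_{w'}=\rho_{ww'}\;j_{(ww')^{-1}C,\,w'^{-1}C}\;j_{w'^{-1}C,\,C}.$$
So \eqref{eq:j2} gives $B_wB_{w'}=B_{ww'}$ whenever $l(ww')=l(w)+l(w')$.

Let $s=s_H$ be a simple reflection of $W_0$. Choose a chamber $D\subset\mathcal C$ with a face on $H$. By \eqref{eq:j2}, the maps $j_{D,C}$ and $j_{C,D}$ are mutually inverse, and $j_{sC,C}=j_{sC,sD}\,j_{sD,D}\,j_{D,C}$. Hence
$$B_s=j_{C,D}\,(\rho_s\,j_{sD,D})\,j_{D,C},$$
and $B_s^2=1+\beta_HB_s$ by (ii).

Finally, let $t_H$ be the square root of $u_H$ such that $t_H-t_H^{-1}=\beta_H$. It is constant on the $\widetilde W$-orbits. The elements $t_HB_{s_H}$, for $s_H$ simple, and the elements $B_\omega$, for $\omega\in\Omega$, satisfy the defining relations of $\bfH(W_0,u)\rtimes\Omega$. The resulting homomorphism is bijective by Lemma \ref{lem:basis}.
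\end{proof}

\section{The cocycle}\label{sec:cocycle}

In this section we show that the extension assumed in \S\ref{sec:inter} always exists. We first treat all ordinary irreducible characters of Levi subgroups. The non-cuspidal ones are needed to pass to positive characteristic.

\subsection{Ordinary cuspidal characters}

Let $\lambda$ be an ordinary cuspidal irreducible character of $L$, and let $W(L,\lambda)$ be its stabilizer in $N_G(L)/L$. Let $W_\lambda$ be the normal subgroup generated by the reflections $s_H$ such that $v_H(\lambda)\neq0$. By Theorem \ref{thm:rankone}, these are the reflections whose Howlett-Lehrer parameter is not $1$. We use two known results.
\begin{itemize}
\item[(L)] If the centre of $\bfG$ is connected, then $W(L,\lambda)$ is a Coxeter group and $\End(R_L^G\lambda)$ is its Iwahori-Hecke algebra with parameters positive powers of $q$. In particular $W(L,\lambda)=W_\lambda$. See \cite[thm.~8.6]{Lu84}.
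\item[(G)] For any $\bfG$, the character $\lambda$ extends to its stabilizer in $N_G(L)$. See \cite[thm.~8.6]{Lu84} and \cite{Ge}.
\end{itemize}

\begin{lemma}\label{lem:abelian}
The group $W(L,\lambda)/W_\lambda$ is abelian.
\end{lemma}

\begin{proof}
Choose a regular embedding $\bfG\subset\bfG'$, so that $\bfG'$ has connected centre and the same derived subgroup as $\bfG$. Let $L'$ be the Levi subgroup of $G'$ which corresponds to $L$. We identify $N_{G'}(L')/L'$ with $N_G(L)/L$. This group acts trivially on the abelian group $L'/L\simeq G'/G$.

Let $\lambda'\in\Irr(L')$ lie over $\lambda$. It is cuspidal. The groups $G$ and $G'$ have the same unipotent radicals, so each element $v_H\in\Lambda L$ is the same for both, and it is central in $\Lambda L'$. Hence $v_H(\lambda')=v_H(\lambda)$ for all $H$. By (L) we get $W(L',\lambda')=W_{\lambda'}=W_\lambda$.

If $w\in W(L,\lambda)$, then ${}^w\lambda'=\lambda'\theta_w$ for a linear character $\theta_w$ of $L'/L$, which is unique modulo the stabilizer of $\lambda'$ in $\Irr(L'/L)$. The map $w\mapsto\theta_w$ is a homomorphism to an abelian group, with kernel $W_\lambda$.
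\end{proof}

\subsection{Extensions in characteristic zero}\label{sec:ext0}

\begin{lemma}\label{lem:coxeter}
Let $\bfH$ be a semisimple Iwahori-Hecke algebra over $\bbC$ of a finite Coxeter group. Let $A$ be a finite group acting on the Coxeter graph and preserving the parameters. Then each $A$-stable simple $\bfH$-module extends to $\bfH\rtimes A$.
\end{lemma}

\begin{proof}
We may assume that $A$ is the group of all automorphisms of the graph which preserve the parameters and the module. The algebra and the module are tensor products over the connected components of the graph. Accordingly, $A$ is a product of wreath products $A_i\wr\frakS_{n_i}$, where $A_i$ acts faithfully on a connected Coxeter graph and fixes the corresponding tensor factor. The group $A_i$ is cyclic or isomorphic to $\frakS_3$, so $H^2(A_i,\bbC^\times)=1$ and this factor extends. We then let $\frakS_{n_i}$ permute the $n_i$ copies of the extension.
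\end{proof}

\begin{proposition}\label{prop:ext0}
Let $K$ be a Levi subgroup of $G$. Each $\chi\in\Irr(K)$ extends to its stabilizer $\widetilde K$ in $N_G(K)$.
\end{proposition}

\begin{proof}
Let $(L,\lambda)$ be a cuspidal pair of $K$ such that $\chi$ occurs in $R_L^K\lambda$. By (G) we may apply Proposition \ref{prop:pres} with $k=\bbC$, both to $\widetilde K$ and to $K$. Let $\widetilde W=W_0\rtimes\Omega$ be the group attached to $\widetilde K$. Then the group attached to $K$ is $W_0\rtimes\Omega_K$, where $\Omega_K=\Omega\cap(K/L)$ is normal in $\Omega$. Writing $\bfH=\bfH(W_0,u)$, we get
$$\End_K(R_L^K\lambda)=\bfH\rtimes\Omega_K\ \subset\ \bfH\rtimes\Omega=\End_{\widetilde K}(\Ind_K^{\widetilde K}R_L^K\lambda).$$
These algebras are semisimple, hence so is $\bfH$. By Frobenius reciprocity, restriction from $\widetilde K$ to $K$ corresponds to restriction of right modules from the second algebra to the first.

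Let $\phi=\Hom_K(R_L^K\lambda,\chi)$, a simple $\bfH\rtimes\Omega_K$-module. An irreducible character of $\widetilde K$ over $\chi$ restricts to a multiple of $\chi$. So some $\bfH\rtimes\Omega$-module restricts to a nonzero multiple of $\phi$, and $\phi$ is $\Omega$-stable. It suffices to extend $\phi$ to $\bfH\rtimes\Omega$. Indeed, the irreducible character of $\widetilde K$ attached to such an extension contains $\chi$ exactly once, hence restricts to $\chi$.

\smallskip

The pointwise stabilizer of $X_K$ in the reflection group $W_\lambda$ is generated by reflections, so it equals $W_0$. Hence $\Omega_K\cap W_\lambda=1$. In other words, the homomorphism
$$\pi:\Omega\longrightarrow W(L,\lambda)/W_\lambda$$
is injective on $\Omega_K$. Its target is abelian by Lemma \ref{lem:abelian}.

Let $\phi_0$ be a simple $\bfH$-submodule of $\phi$ and let $A$ be its stabilizer in $\Omega$. Since $\phi$ is $\Omega$-stable, we have $\Omega=A\,\Omega_K$. By Lemma \ref{lem:coxeter}, $\phi_0$ has an extension $\widetilde\phi_0$ to $\bfH\rtimes A$. By Clifford theory, $\phi$ is induced from the module $\widetilde\phi_0\otimes\eta$ of $\bfH\rtimes(A\cap\Omega_K)$, for some irreducible character $\eta$ of $A\cap\Omega_K$. This group embeds through $\pi$ in an abelian group. So $\eta$ is linear, and it is the restriction of a linear character $\widetilde\eta$ of $A$ which factors through $\pi$. As $\Omega=A\,\Omega_K$, the $\bfH\rtimes\Omega$-module induced from $\widetilde\phi_0\otimes\widetilde\eta$ extends $\phi$.
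\end{proof}

\subsection{Extensions in positive characteristic}

The passage to Brauer characters is a general fact about finite groups, proved by a standard reduction to Sylow subgroups.

\begin{lemma}\label{lem:modular}
Let $L$ be a normal subgroup of a finite group $\Gamma$. Assume that each ordinary irreducible character of $L$ extends to its stabilizer in $\Gamma$. Then each simple $kL$-module extends to its stabilizer in $\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $\ell>0$. Let $E$ be a simple $kL$-module which does not extend to its stabilizer $\Gamma_E$. The obstruction is a class in $H^2(\Gamma_E/L,k^\times)$, and its order is prime to $\ell$. So there are a prime $r\neq\ell$ and a Sylow $r$-subgroup $Q=\Gamma_1/L$ of $\Gamma_E/L$ such that $E$ does not extend to $\Gamma_1$.

Represent the obstruction for $\Gamma_1$ by a cocycle with values in a cyclic $r$-group $Z\subset k^\times$. Let $\widehat Q$ be the corresponding central extension of $Q$ by $Z$, and let $\widehat\Gamma=\Gamma_1\times_Q\widehat Q$. This group contains $L$ as a normal subgroup with quotient $\widehat Q$. The module $E$ extends to a $k\widehat\Gamma$-module $\widehat E$, on which $Z$ acts by a faithful character $\zeta$. No linear character of $\widehat Q$ restricts to $\zeta$, since twisting $\widehat E$ by its inverse would extend $E$ to $\Gamma_1$. As $\widehat Q$ is an $r$-group, all its irreducible characters over $\zeta$ have degree divisible by $r$.

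The Brauer character of $\widehat E$ is an integral combination of reductions of characters $\Theta\in\Irr(\widehat\Gamma)$ over $\zeta$. We show that the multiplicity of $E$ in the reduction of each $\Theta|_L$ is divisible by $r$. This is a contradiction, because $\widehat E|_L=E$.

Let $\chi$ be a constituent of $\Theta|_L$. The $Q$-conjugates of $\chi$ occur in $\Theta|_L$ with the same multiplicity, and they all contain $E$ with the same multiplicity. So we are done if $\chi$ is not $Q$-stable. If $\chi$ is $Q$-stable, it has an extension $\widetilde\chi$ to $\Gamma_1$ by assumption. By Gallagher's theorem, $\Theta=\widetilde\chi\,\theta$ for some $\theta\in\Irr(\widehat Q)$ over $\zeta$. Then $\Theta|_L=\theta(1)\chi$, and $r$ divides $\theta(1)$.
\end{proof}

Proposition \ref{prop:ext0} and Lemma \ref{lem:modular} give the following.

\begin{theorem}\label{thm:ext}
Let $L$ be a Levi subgroup of $G$. Each simple $kL$-module extends to its stabilizer in $N_G(L)$.\qed
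\end{theorem}

\section{The ramified Hecke algebras}\label{sec:main}

\subsection{The main theorem}

Let $b$ be a block of $kL$. We denote by $\scrA_b$ the set of hyperplanes $H$ of $X_L$ such that $v_H(b)\neq0$, and by $W_b$ the group generated by the reflections $s_H$ for $H\in\scrA_b$. Recall that $v_H(b)$ is the image in $k$ of the number \eqref{eq:v}, computed in the group $M_H$ for any ordinary irreducible character $\psi$ of $b$.

\begin{theorem}\label{thm:main}
Let $G$ be a finite reductive group over $\bbF_q$ and let $k$ be an algebraically closed field of non-defining characteristic. Let $(L,E)$ be a cuspidal pair of $kG$, and let $b$ be the block of $E$.
\begin{itemize}
\item[$\mathrm{(a)}$] The group $W_b$ is a normal subgroup of $W(L,E)$, with set of reflecting hyperplanes $\scrA_b$. We have $W(L,E)=W_b\rtimes\Omega_E$, where $\Omega_E$ is the stabilizer of a chamber of $W_b$.
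\item[$\mathrm{(b)}$] For each $H\in\scrA_b$, the solutions $u_H\in k^\times$ of
$$u_H+u_H^{-1}-2=v_H(b)$$
are powers of $q$.
\item[$\mathrm{(c)}$] For any $W(L,E)$-invariant choice of these solutions, there is an isomorphism of $k$-algebras
$$\scrH(kG,E)\simeq\bfH(W_b,u)\rtimes\Omega_E.$$
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:ext}, the module $E$ extends to its stabilizer in $N_G(L)$. So \S\ref{sec:pres} applies with $K=\widetilde K=G$. By Proposition \ref{prop:v} we have $v_H(E)=v_H(b)$ for all $H$, hence $\scrA=\scrA_b$. This gives (a). Part (b) is Theorem \ref{thm:rankone}(c). Part (c) follows from Proposition \ref{prop:pres}, because $T_w\mapsto T_{w^{-1}}$ and $\omega\mapsto\omega^{-1}$ define an anti-automorphism of $\bfH(W_b,u)\rtimes\Omega_E$.
\end{proof}

\subsection{Consequences}

Exchanging $u_H$ with its inverse if necessary, we may write $u_H=q^{c(H)}$ with $c(H)\geqslant0$. Thus every ramified Hecke algebra is the specialization at $q$ of a generic extended Iwahori-Hecke algebra with a non-negative integral weight function. Since the simple modules of $\scrH(kG,E)$ index the series of $(L,E)$, we also get the following.

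\begin{corollary}
Two cuspidal simple $kL$-modules which lie in the same block and have the same stabilizer in $N_G(L)$ have isomorphic ramified Hecke algebras. In particular, their Harish-Chandra series have the same number of elements.\qed
\end{corollary}

The next result computes the parameters from the tables in characteristic zero. It does not require $E$ to be a constituent of the reduction of $\lambda$.

\begin{corollary}\label{cor:lift}
Assume that the block of the cuspidal module $E$ contains an ordinary cuspidal character $\lambda$. For $s_H\in W_\lambda$, let $q^{c(H)}$ be its parameter in $\End(R_L^G\lambda)$. Then $\scrA_b$ consists of the reflecting hyperplanes $H$ of $W_\lambda$ such that $q^{c(H)}\neq1$ in $k$, and one can take $u_H=q^{c(H)}$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:rankone} over $\bbC$, we have $v_H(\lambda)=(q^{c(H)}-1)^2q^{-c(H)}$ if $s_H\in W_\lambda$, and $v_H(\lambda)=0$ otherwise. Now apply Theorem \ref{thm:main} with $\psi=\lambda$.
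\end{proof}

\begin{remark}
The invariant $v_L^G$ also carries information on simple modules $E$ which are not cuspidal. If $R_L^G(E)$ is simple, then $y$ acts on it by a scalar. This scalar is $1$ by \eqref{eq:pr}, so $v_L^G(E)=0$. Hence, if $\ell$ does not divide the number \eqref{eq:v}, no simple module in the block of $\psi$ induces to a simple module.
\end{remark}

\subsection{Examples}

We assume that $\ell$ is odd. In the first two examples we take for $\psi$ the trivial character, and we compute $f$ with \eqref{eq:f}.

\begin{example}
Let $G=G_2(q)$ and let $L$ be either maximal Levi subgroup. The nontrivial constituents of $R_L^G(1)$ are unipotent characters with $a=1$ and $A=5$, so they have $f=0$. We also have $f(1_G)=6$ and $f(1_L)=1$. The eigenvalues of $y$ are therefore $q^5$ and $q^{-1}$, and \eqref{eq:two} gives
$$v_L^G(1)=(q^5-1)(1-q^{-1}).$$
If $\ell\mid q+1$, this is congruent to $-4$. So the cuspidal constituent of the Steinberg module of $L$ has parameter $-1$.
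\end{example}

\begin{example}
Let $G=\Sp_6(q)$ and $L=\Sp_4(q)\times\GL_1(q)$. The two nontrivial constituents of $R_L^G(1)$ have $f=3$, while $f(1_G)=9$ and $f(1_L)=4$. So again $v_L^G(1)=(q^5-1)(1-q^{-1})$. If $\ell\mid q^2+1$, this is congruent to $-2$. Hence every cuspidal module in the principal block of $L$ has parameter $q^{\pm1}$. This agrees with Corollary \ref{cor:lift}: the block contains the cuspidal unipotent character of $\Sp_4(q)$, whose parameter is $q^3\equiv q^{-1}$.
\end{example}

\begin{example}
Let $G=E_8(q)$. We use the parameters of the cuspidal unipotent characters given in \cite{Lu78}, together with Corollary \ref{cor:lift}.

First let $L$ be of type $E_7$. Every cuspidal module in the block of one of the two cuspidal unipotent characters of $L$ has parameter $q^{15}$, provided that $q^{15}\neq1$ in $k$.

Next let $L$ be of type $D_4$. Then $N_G(L)/L$ is a Weyl group of type $F_4$, and the cuspidal unipotent character $\lambda$ of $L$ has parameters $q$ and $q^4$. Suppose that $\ell\mid q+1$, and let $E$ be any cuspidal module in the block of $\lambda$. The group $W_b$ is generated by the twelve reflections with parameter $q$, so it is a Weyl group of type $D_4$. We obtain
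$$\scrH(kG,E)\simeq\bfH(W(D_4),-1)\rtimes\Omega_E,$$
where $\Omega_E$ is the stabilizer of $E$ in the group $W(F_4)/W(D_4)\simeq\frakS_3$.
\end{example}

\end{document}
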